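\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Afr}{\mathfrak A}
\newcommand{\ee}{\mathsf e}
\newcommand{\NN}{\mathsf N}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
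\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Singular sets and convergence of the Yang-Mills flow]{Singular sets and convergence of the Yang-Mills flow on Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hermitian-Yang-Mills flow on a reflexive sheaf over an arbitrary compact Hermitian manifold has bounded Yang-Mills energy. Its bubbling set is the singular set of the Harder-Narasimhan-Seshadri filtration, and the analytic and algebraic multiplicities agree. Away from this set the connections converge smoothly, at a polynomial rate and without gauge transformations, to the canonical connection on the double dual of the graded sheaf. The main step is a direct estimate for the metrics which does not presuppose an energy bound.
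\end{abstract}

\maketitle

\section{Introduction}

This paper describes the behavior at infinite time of the Yang-Mills flow on a reflexive sheaf $\Ecal$ over a compact Hermitian manifold $(X,\omega)$ of dimension $n\geq2$. No condition is imposed on $\omega$. Informally, curvature concentrates exactly along a subvariety that can be read off from $\Ecal$, in an amount that can also be read off from $\Ecal$, and everywhere else the connections themselves converge. We begin with the analytic and algebraic background.

Write $K_A=\ii\Lambda_\omega F_A$. The flow of integrable unitary connections that we consider is
\begin{equation}\label{eqn:flow}
\frac{\partial A}{\partial t}=\frac12(\dbar_A-\partial_A)K_A .
\end{equation}
For K\"ahler $\omega$ it is the Yang-Mills flow, up to a rescaling of time. It exists for all time by Donaldson \cite{Do1}, and by Bando and Siu \cite{BS} for reflexive sheaves. Chern-Weil theory then bounds the energy $\int|F_{A_t}|^2$, and the analysis of the limit rests on this bound. By the work of Uhlenbeck \cite{Uh}, Tian \cite{Ti} and Hong-Tian \cite{HT}, subsequences converge modulo gauge away from a \emph{bubbling set} $Z^{an}$, and the energy lost in the limit is carried by an analytic cycle of codimension $2$. On Hermitian manifolds long time existence is due to Zhang \cite{Zh}. Nie and Zhang \cite{NZ} obtained subsequential limits when $\partial\dbar\omega^{n-1}=0$ and $\partial\dbar\omega^{n-2}=0$. The second, \emph{astheno-K\"ahler}, condition supplies the energy bound.

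On the algebraic side, $\Ecal$ has a Harder-Narasimhan-Seshadri (HNS) filtration. Its graded sheaf $\Gr(\Ecal)$ is locally free off a subvariety $Z^{alg}$ of codimension at least $2$. Each codimension $2$ component $Z_j$ of $Z^{alg}$ has a multiplicity $m_j^{alg}$, the generic length of $\Gr(\Ecal)^{**}/\Gr(\Ecal)$ along $Z_j$. In the K\"ahler case the limit of the flow is $\Gr(\Ecal)^{**}$. This is due to Daskalopoulos \cite{Da} and R\aa de \cite{Ra} for curves, Daskalopoulos-Wentworth \cite{DW1} for surfaces, Jacob \cite{Ja} and Sibley \cite{Sib} in all dimensions, and Li-Zhang-Zhang \cite{LZZ2} for reflexive sheaves; see \cite{JZ} for Higgs sheaves. Chen, Li, Zhang and Zhang \cite{CLZZ} recently proved it for bundles over Gauduchon astheno-K\"ahler manifolds. The equality $Z^{an}=Z^{alg}$, with multiplicities, was proved for bundles over K\"ahler manifolds by Sibley and Wentworth \cite{SW}, following \cite{DW2} for surfaces and the partial result \cite{CJ}.

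We remove three restrictions from the theorem of \cite{SW}: the K\"ahler condition, local freeness, and the gauge transformations. Admissible metrics and admissible solutions of \eqref{eqn:flow} are defined, and shown to exist, in Section \ref{sec:admissible}. If $\Ecal$ is locally free they are simply the smooth ones.

\begin{theorem}\label{thm:main}
Let $\Ecal$ be a reflexive sheaf on a compact Hermitian manifold $(X,\omega)$, and let $A_t$, $0\leq t<\infty$, be an admissible solution of \eqref{eqn:flow} on $\Ecal$. Then:
\begin{enumerate}[(1)]
\item For every sequence $t_i\to\infty$, the bubbling set of $A_{t_i}$ is $Z^{alg}$.
\item There is a connection $A_\infty$ over $X-Z^{alg}$ such that, with no change of gauge,
\[
\|A_t-A_\infty\|_{C^k(U)}=O(t^{-\alpha})
\]
for all $U\Subset X-Z^{alg}$, all $k$ and all $\alpha<1/4$. It is unitarily equivalent to the direct sum of the admissible Hermitian-Einstein connections on the stable summands of $\Gr(\Ecal)^{**}$.
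\item The energy $\int_X|F_{A_t}|^2dvol_\omega$ is bounded, and as $t\to\infty$ we have the following convergence of currents and of measures on $X$:
\begin{align}
\tr(F_{A_t}\wedge F_{A_t})&\longrightarrow\tr(F_{A_\infty}\wedge F_{A_\infty})+8\pi^2\sum_jm_j^{alg}[Z_j],\label{eqn:current}\\
|F_{A_t}|^2dvol_\omega&\longrightarrow|F_{A_\infty}|^2dvol_\omega+8\pi^2\sum_jm_j^{alg}\,\mathcal H^{2n-4}\lfloor Z_j .\label{eqn:measure}
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Whether the energy stays bounded without the astheno-K\"ahler condition is asked in the introduction of \cite{CLZZ}. Part (3) answers this, and part (2) removes that condition from their identification of the limit.
\item To our knowledge, convergence without gauge transformations in the presence of bubbling is new even for bundles over K\"ahler surfaces. For curves it is due to R\aa de \cite{Ra}. We do not claim that the exponent $1/4$ is optimal.
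\item Pan \cite{Pan} notes that it is unclear whether Hermitian-Einstein metrics on reflexive sheaves have square integrable curvature in the non-K\"ahler setting. Proposition \ref{prop:L2} shows that they do when $X$ is smooth.
\end{enumerate}
\end{remark}

A large part of the proof does not involve the flow. Call a sequence of admissible metrics $H_i$ \emph{minimizing} if $K_{H_i}$ is uniformly bounded and $\|K_{H_i}\|_{L^2}$ tends to the Atiyah-Bott lower bound (see \eqref{eqn:excess}).

\begin{theorem}\label{thm:sequence}
The Chern connections of a minimizing sequence converge modulo gauge in $W^{1,q}_{loc}(X-Z^{alg})$, for all $q<\infty$, to the direct sum of the Hermitian-Einstein connections on the stable summands of $\Gr(\Ecal)^{**}$. Their energies are bounded, their bubbling set is $Z^{alg}$, and they satisfy \eqref{eqn:current} and \eqref{eqn:measure}.
\end{theorem}

The usual order of the argument is reversed here. We first estimate the metrics on $X-Z^{alg}$, and deduce the energy bound afterwards. A direct estimate of this kind was asked for in \cite{LZZ1}, where one case is treated. Ours uses orthonormal bases of holomorphic maps from a fixed sheaf into $\Ecal$, an idea familiar from Quot scheme arguments in the projective case \cite{GSTW}; see also \cite{Zhou} for K\"ahler surfaces. In place of a power of an ample line bundle we use a sheaf built from the filtration, modelled on Gabber's construction of projective generators \cite[2.14]{Del}. Multiplicities are computed on transverse slices by Chern-Simons forms, as in \cite{DW2,SW,CS}.

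The paper is organized as follows. Section \ref{sec:prelim} contains definitions and the basic facts about admissible metrics. Section \ref{sec:estimate} proves the estimate away from $Z^{alg}$. Section \ref{sec:compare} compares the singular sets and completes the proof of Theorem \ref{thm:sequence}. In Section \ref{sec:flow} we show that the flow is minimizing at a definite rate, and use this to remove the gauge transformations.

\section{Preliminaries}\label{sec:prelim}

\subsection{Analysis off a subvariety}

We assume that $X$ is connected and put $\Delta=\ii\Lambda_\omega\partial\dbar$. Let $\omega_G$ be a Gauduchon metric conformal to $\omega$ \cite{Ga}, and let $dV$ be the probability measure proportional to $\omega\wedge\omega_G^{n-1}$. Then $\int_X\Delta\varphi\,dV=0$ for all smooth $\varphi$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(dV)$. Curvature is normed so that
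\begin{equation}\label{eqn:hodge}
\tr(F\wedge F)\wedge\frac{\omega^{n-2}}{(n-2)!}=(|F|^2-|K|^2)\,dvol_\omega .
\end{equation}

Let $Y\subset X$ be an analytic set of codimension $p\geq2$, and put $\rho=\min(\dist(\cdot,Y),1/2)$. The set $\{\rho\leq\varepsilon\}$ has volume $O(\varepsilon^{2p})$. Fix cut-off functions $\chi_\varepsilon$ equal to $0$ on $\{\rho\leq\varepsilon\}$ and to $1$ on $\{\rho\geq2\varepsilon\}$, with $|\nabla^j\chi_\varepsilon|\leq C_j\varepsilon^{-j}$. Then $\|d\chi_\varepsilon\|\to0$.

Let $\Fcal$ be a coherent sheaf which is locally free off $Y$. A smooth metric on $\Fcal|_{X-Y}$ is \emph{moderate} if every local section of $\Fcal$ or $\Fcal^*$ has norm $O(\rho^{-N})$ for some $N$. If $g_a$ are local equations for $Y$, then powers of the $g_a$ annihilate any coherent sheaf supported on $Y$, and $\sum|g_a|\geq c\rho^N$ by \L ojasiewicz's inequality. Hence moderate metrics induce moderate metrics on duals, tensor products, subsheaves and quotients that are locally free off $Y$. By Hartogs' theorem, holomorphic maps over $X-Y$ between two such sheaves form a finite dimensional space, and they grow polynomially in $\rho^{-1}$.

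\begin{lemma}\label{lem:removable}
\begin{enumerate}[(1)]
\item There is $\Gamma\in L^1(X)$, smooth off $Y$, such that $\Gamma\leq-\rho^{-2}$ and $\Delta\Gamma$ is constant off $Y$.
\item Let $U$ be open, and let $\varphi$ be smooth on $U-Y$ with $|\varphi|\leq C|\log\rho|$. If $\Delta\varphi\geq g$ on $U-Y$ with $g$ bounded, then $\Delta\varphi\geq g$ on $U$ as distributions.
\item Let $s$ be a holomorphic section over $U-Y$ of a sheaf with a moderate metric satisfying $|K|\leq C_0$. For $U'\Subset U$ we have $\sup_{U'}|s|^2\leq C\int_U|s|^2dV$, where $C$ depends only on $C_0,U,U'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the Green's function of $\Delta$ to be at most $-c\dist(x,y)^{2-2n}$, and integrate it against the sum of the volume measures of the components of $Y$. By Lelong's bound, a ball of radius $\rho$ centered on $Y$ has measure at least $c\rho^{2n-4}$. So a multiple of the resulting potential satisfies (1). For (2), the function $\max(\varphi+\varepsilon\Gamma,-M)$ is constant near $Y$; let $M\to\infty$ and then $\varepsilon\to0$. For (3), apply (2) to $\log(1+|s|^2)$ to see that $s$ is locally bounded. Then apply it to $\Delta|s|^2\geq-C_0|s|^2$ and use the mean value inequality.
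\end{proof}

For a hermitian holomorphic bundle over $X-Y$, let $W^{1,2}$ be the space of sections with $u,\nabla u\in L^2$. By truncating $|u|$ and multiplying by $\chi_\varepsilon$, one sees that compactly supported sections are dense. By Kato's inequality $|u|\in W^{1,2}(X)$, so $W^{1,2}$ embeds in $L^{2n/(n-1)}$, and compactly in $L^2$. In particular, the Poincar\'e inequality holds on the orthogonal complement of the parallel sections.

Write $\nabla=\nabla'+\dbar$, $\Box'=g^{j\bar k}\nabla_{\bar k}\nabla_j$ and $\Box''=g^{j\bar k}\nabla_j\nabla_{\bar k}$, so that $K=\Box''-\Box'$. There is a smooth $(1,0)$ vector field $\theta$ on $X$ such that, for compactly supported $\phi$,
\begin{equation}\label{eqn:parts}
-\langle\Box'u,\phi\rangle=\langle\nabla'u,\nabla'\phi\rangle+\langle\nabla_\theta u,\phi\rangle,\qquad
-\langle\Box''u,\phi\rangle=\langle\dbar u,\dbar\phi\rangle+\langle\nabla_{\bar\theta}u,\phi\rangle .
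\end{equation}
The defining property of $dV$ says that $\theta$ is divergence free. Hence if $K$ is bounded and $u,\phi\in W^{1,2}$,
\begin{align}
|\langle Ku,\phi\rangle|&\leq C\|\nabla u\|\,(\|\nabla\phi\|+\|\phi\|),\label{eqn:B1}\\
\langle Ku,u\rangle&=\|\nabla'u\|^2-\|\dbar u\|^2-2\operatorname{Re}\langle\nabla_{\bar\theta}u,u\rangle .\label{eqn:B2}
\end{align}
Applying \eqref{eqn:B2} to $\chi_\varepsilon u$ shows that a bounded section with $\dbar u\in L^2$ lies in $W^{1,2}$.

\subsection{Admissible metrics and the flow}\label{sec:admissible}

Let $\Ecal$ be reflexive. Its singular set $S=\sing\Ecal$ has codimension at least $3$. In this subsection $Y=S$.

\begin{definition}
A metric $H$ on $\Ecal|_{X-S}$ is \emph{admissible} if it is moderate and $K_H$ is bounded.
\end{definition}

Bando and Siu require $F_H\in L^2$ in place of moderate growth. On a K\"ahler manifold their metrics are moderate by \cite[Theorem 2]{BS}, so the next result shows that the two definitions agree there.

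\begin{proposition}\label{prop:L2}
If $H$ is admissible, then $F_H\in L^2$, and $\tr(F_H\wedge F_H)$ is a closed current on $X$.
\end{proposition}

\begin{proof}
The statement is local. Dualizing a presentation of $\Ecal^*$ embeds $\Ecal$ in $\Ocal^N$, as a subbundle off $S$. The induced metric $H'$ is moderate and has seminegative curvature $F'$. So $|F'|\leq C\Delta\psi$, where $\psi=O(|\log\rho|)$ is the logarithm of the squared $H'$-norm of a generator of $\det\Ecal$. Moreover $\tr(F'\wedge F')$ is locally integrable, being the pullback of a smooth form on a Grassmannian by a meromorphic map.

Write $H=H'e^s$, so that $|s|\leq C|\log\rho|$, and let $F_\tau$ be the curvature of $H'e^{\tau s}$. As in \cite{Do1}, we have $\partial_\tau F_\tau=\dbar\nabla'_\tau s$, and therefore
\[
\partial_\tau\tr(s\ii F_\tau)=\gamma_\tau-\tfrac12\ii\partial\dbar|s|^2,\qquad\gamma_\tau=\ii\tr(\nabla_\tau's\wedge\dbar s)\geq0 .
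\]
Also $\partial_\tau\tr(F_\tau\wedge F_\tau)=2\dbar\partial\tr(sF_\tau)$. Integrating in $\tau$ gives, off $S$,
\begin{gather*}
\tr(F_H\wedge F_H)-\tr(F'\wedge F')=2\ii\partial\dbar R,\qquad R=\tr(s\ii F')+\int_0^1(1-\tau)\gamma_\tau\,d\tau,\\
\int_0^1\Lambda_\omega\gamma_\tau\,d\tau=\tfrac12\Delta|s|^2+\tr\bigl(s(K_H-K_{H'})\bigr).
\end{gather*}
Thus $|R|\leq C\bigl(\Delta|s|^2+C|\log\rho|(1+\Delta\psi)\bigr)$. Integrate this against a cut-off function supported where $\rho$ is comparable to $\varepsilon$, and move $\Delta$ onto the cut-off. Since $S$ has codimension at least $3$, we find $\int_{\varepsilon\leq\rho\leq2\varepsilon}|R|\leq C\varepsilon^4\log^2\varepsilon$ on compact sets. So for a test function $\zeta\geq0$, the integral $\int R\wedge\partial\dbar(\zeta\chi_\varepsilon\omega^{n-2})$ is bounded as $\varepsilon\to0$. By \eqref{eqn:hodge}, $\int\zeta|F_H|^2<\infty$.

The form $\tr(F_H\wedge F_H)$ is now integrable, so its differential is a flat current of dimension $2n-5$. This current is supported on $S$, which has real dimension at most $2n-6$. It vanishes by \cite[4.1.20]{Fed}.
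\end{proof}

The $L^2$ bound just obtained is uniform over uniformly equivalent metrics with uniformly bounded $K$.

Equation \eqref{eqn:flow} is equivalent to
\begin{equation}\label{eqn:metricflow}
H^{-1}\partial_tH=-K_H .
\end{equation}
Indeed, the solution of $\partial_tg=-\frac12gK_H$, $g_0=1$, is an isometry from $H_t$ to $H_0$ which carries the Chern connection of $H_t$ to $A_t$. We pass freely between the two descriptions. A solution is \emph{admissible} if it is smooth on $(X-S)\times[0,\infty)$, $H_0$ is admissible, and $K$ is bounded on finite time intervals. Every $H_t$ is then admissible. One has $(\partial_t-\Delta)|K|^2=-|\nabla K|^2$. The maximum principle, applied to $|K|^2+\varepsilon\Gamma$, shows that $\sup|K_t|$ is nonincreasing. Integration against $\chi_\varepsilon^2$ gives
\begin{equation}\label{eqn:energy}
\|K_s\|^2-\|K_t\|^2=\int_s^t\|\nabla K\|^2 .
\end{equation}

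We will use the following local estimate (cf.\ \cite[Proposition 1]{BS}).

\begin{lemma}\label{lem:local}
A family of metrics on the trivial bundle over a ball, with $C^{-1}\leq H\leq C$ and $|K_H|\leq C$, is bounded in $W^{2,q}$ on smaller balls for all $q<\infty$. Solutions of \eqref{eqn:metricflow} satisfying these bounds on a time interval have interior bounds on all derivatives.
\end{lemma}

\begin{proof}
For two such metrics, $h=H^{-1}H'$ satisfies $\Delta\tr h\geq c|\dbar h|^2-C$. Taking $H$ flat bounds the family in $W^{1,2}_{loc}$, so any sequence has a subsequence $H_i$ converging in $L^1_{loc}$. The nonnegative functions $\tr(H_i^{-1}H_j+H_j^{-1}H_i-2)$ have Laplacian bounded below and tend to $0$ in $L^1_{loc}$, hence locally uniformly. So the family is equicontinuous.

Now $|\Delta H|\leq C(1+|dH|^2)$. If $dH$ were not locally bounded, choosing points of nearly maximal gradient and rescaling would give functions on the unit ball with gradient at most $2$, gradient $1$ at the origin, bounded Laplacian, and oscillation tending to $0$. This contradicts the interior $C^{1,\alpha}$ estimate. The $W^{2,q}$ bound follows. Along the flow $H$ is also Lipschitz in time, so $dH$ is H\"older continuous in space and time, and the Schauder estimates apply.
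\end{proof}

\begin{proposition}
Admissible metrics exist, and each is the initial value of an admissible solution.
\end{proposition}

\begin{proof}
We use the exhaustion method of \cite{Sim}. Suppose that $H_0$ is moderate and $|K_{H_0}|\leq\Delta\psi+C$ off $S$, where $C\log\rho\leq\psi\leq0$. Solve \eqref{eqn:metricflow} with Dirichlet boundary values $H_0$ on an exhaustion of $X-S$ \cite{Zh}. Then $|K|$ is a subsolution of the heat equation which vanishes on the boundary, so $|K_t|\leq e^{t\Delta}(\Delta\psi+C)$. Integrating in time gives $|\log(H_0^{-1}H_t)|\leq Ct-\psi$. By Lemma \ref{lem:local} we may pass to a limit, and $H_t$ is admissible for $t>0$. The case $\psi=0$ proves the second assertion. For the first, start from a moderate metric with $K\geq-C$, such as the reference metric of \cite[Theorem C]{Pan}. Define $\psi$, up to a constant, by requiring $e^\psi\det H_0$ to be a smooth metric on $\det\Ecal$.
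\end{proof}

\subsection{The HNS filtration and the two singular sets}

For a torsion-free sheaf $\Fcal$ put $\deg\Fcal=\int K_h\,dV$, where $h$ is any smooth metric on $\det\Fcal$. This is a positive multiple of the usual $\omega_G$-degree. By \cite{Br} there is an HNS filtration
\[
0=\Ecal_0\subset\Ecal_1\subset\dots\subset\Ecal_\ell=\Ecal
\]
whose quotients $\Qcal_k=\Ecal_k/\Ecal_{k-1}$ are torsion-free and stable, with slopes $\mu_1\geq\dots\geq\mu_\ell$. We fix one. The $\Ecal_k$ are reflexive. Put $r_k=\rank\Ecal_k$, $r=r_\ell$, $q_k=\rank\Qcal_k$, and
\[
\Gr(\Ecal)=\bigoplus\Qcal_k,\qquad\Gcal_k=\Qcal_k^{**},\qquad\Gcal=\bigoplus\Gcal_k,\qquad Z=Z^{alg}=\sing\Gr(\Ecal),\qquad X^\circ=X-Z .
\]
Over $X^\circ$ the $\Ecal_k$ are subbundles of $\Ecal$. From now on $Y=Z$. A \emph{splitting} is a smooth, filtration preserving isomorphism $\Gcal\to\Ecal$ which induces the identity on the graded pieces.

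Let $Z_j$ be a codimension $2$ component of $Z$, with ideal $\Ical$, and let $\Tcal=\Gcal/\Gr(\Ecal)$. As in the erratum to \cite{SW}, $m_j^{alg}$ is the generic rank of $\bigoplus_a\Ical^a\Tcal/\Ical^{a+1}\Tcal$ on $Z_j$. It is positive because $\sing\Gcal$ has codimension at least $3$.

We use the following existence theorem: \emph{a stable reflexive sheaf on a compact Gauduchon manifold has a moderate Hermitian-Einstein metric, smooth on its locally free locus}. It is due to Chen and Zhang \cite{CZ}, with the growth estimates given in \cite[Theorem C]{Pan}. After a smooth conformal change we obtain admissible metrics $\hat H_k$ on $\Gcal_k$ with $K=\mu_k$ with respect to $\omega$. Let $\hat H=\bigoplus\hat H_k$, let $\hat A$ be its Chern connection, and let $\hat K=\bigoplus\mu_k$. By stability, the parallel endomorphisms of $\Gcal_k$ are scalars.

Finally, fix $q>2n$. The \emph{bubbling set} $Z^{an}$ of a sequence of connections $A_i$ on $\Ecal$ is the union of $\sing\Ecal$ with the set of points $x$ such that $\|F_{A_i}\|_{L^q(U)}\to\infty$ for every neighborhood $U$ of $x$. For bundles over K\"ahler manifolds, $\varepsilon$-regularity identifies this with the set used in \cite{SW}.

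\section{An estimate away from the algebraic singular set}\label{sec:estimate}

\subsection{Statement of results}

For an admissible metric $H$ put
\begin{equation}\label{eqn:excess}
\ee(H)=\|K_H\|^2-\sum_kq_k\mu_k^2 .
\end{equation}
We will see that $\ee(H)\geq0$. A sequence $H_i$ is minimizing if $\sup_i\sup_X|K_{H_i}|<\infty$ and $\ee(H_i)\to0$. In this section constants may depend on a bound for $|K_H|$, but not otherwise on $H$.

\begin{proposition}\label{prop:key}
Let $H_i$ be minimizing, with Chern connections $A_i$. There are smooth maps $\Phi_i:\Gcal\to\Ecal$ over $X^\circ$ with the following properties on each compact subset of $X^\circ$, for large $i$.
\begin{enumerate}[(1)]
\item Each point has a neighborhood, independent of $i$, with holomorphic frames of $\Ecal$ in which $C^{-1}\leq H_i\leq C$.
\item $\Phi_i$ is invertible, $\Phi_i^*H_i\to\hat H$ in $W^{2,q}$, and $\Phi_i^*A_i\to\hat A$ in $W^{1,q}$, for all $q<\infty$.
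\item $\Phi_i$ is homotopic through isomorphisms to a splitting.
\end{enumerate}
\end{proposition}

The proof has two ingredients. The first is a comparison of $(\Ecal,H)$ with $(\Gcal,\hat H)$ in $L^2$. The second is algebraic, and turns it into a pointwise comparison.

\subsection{An almost parallel isometry}

Let $\pi_k$ be the $H$-orthogonal projection onto $\Ecal_k$, and let $\Psi=\sum\mu_k(\pi_k-\pi_{k-1})$. Put $\Dcal_k=\det\Gcal_1\otimes\dots\otimes\det\Gcal_k$. Over $X^\circ$ there are natural holomorphic maps
\[
\delta_k:\Dcal_k\longrightarrow\Lambda^{r_k}\Ecal,\qquad\iota_k:\Dcal_{k-1}\otimes\Gcal_k\longrightarrow\Lambda^{r_{k-1}+1}\Ecal ,
\]
with $\delta_0=1$. Let $f$ be one of these maps. Its source has a Hermitian-Einstein metric induced by $\hat H$. The Einstein constant $\lambda_f$ is $\deg\Ecal_k$ for $\delta_k$ and $\deg\Ecal_{k-1}+\mu_k$ for $\iota_k$. Letting endomorphisms act on exterior powers as derivations, we have $\Psi f=\lambda_ff$. Let $\hat f$ be the positive multiple of $f$ for which $\|\hat f\|^2$ is the rank of the source. Put
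\[
\NN(H)=\sum_f\frac{\|\nabla f\|^2}{\|f\|^2}.
\]

Define $v_k:\Gcal_k\to\Ecal$ by contracting $\hat\iota_k$ with $\hat\delta_{k-1}$, using the metrics, and let $v=\bigoplus v_k:\Gcal\to\Ecal$. If $\sigma_k$ is the lift of $\Gcal_k$ to $\Ecal_k\cap\Ecal_{k-1}^\perp$, then
\begin{equation}\label{eqn:v}
v_k=b_k|\hat\delta_{k-1}|^2\sigma_k,\qquad v_k^*v_k=|\hat\delta_{k-1}|^2\,\hat\iota_k^*\hat\iota_k,
\end{equation}
for a constant $b_k>0$. In particular $\Psi v=v\hat K$.

\begin{lemma}\label{lem:v}
We have $|v|\leq C$ and
\begin{gather*}
\|K-\Psi\|^2\leq\ee(H),\qquad\NN(H)\leq C\ee(H)^{1/2},\\
\|\nabla v\|^2+\|v^*v-1\|^2+\sum_k\bigl\||\hat\delta_k|^2-1\bigr\|^2\leq C\NN(H).
\end{gather*}
Moreover, $|\hat\delta_\ell|\geq C^{-1}$.
\end{lemma}

\begin{proof}
We have $\Delta\log|\delta_k|^2\geq\deg\Ecal_k-\tr(K\pi_k)$ on $X^\circ$, with equality for $k=\ell$. By Lemma \ref{lem:removable} the same holds on $X$. So $\log|\hat\delta_\ell|$ has bounded oscillation, which gives the last assertion. Integrating,
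\begin{equation}\label{eqn:CW}
\langle K-\Psi,\Psi\rangle=\sum_{k<\ell}(\mu_k-\mu_{k+1})\Bigl(\int\tr(K\pi_k)\,dV-\deg\Ecal_k\Bigr)\geq0 .
\end{equation}
The first inequality follows, since
\begin{equation}\label{eqn:esplit}
\ee(H)=\|K-\Psi\|^2+2\langle K-\Psi,\Psi\rangle .
\end{equation}
Lemma \ref{lem:removable} gives $|\hat f|\leq C$. By \eqref{eqn:B2},
\begin{equation}\label{eqn:freq}
\|\nabla f\|^2=\langle(K-\lambda_f)f,f\rangle=\langle(K-\Psi)f,f\rangle\leq C\|K-\Psi\|\,\|f\|^2 ,
\end{equation}
which is the second inequality. The parallel endomorphisms of the source of $f$ are scalars, so the Poincar\'e inequality gives $\|\hat f^*\hat f-1\|\leq C\|\nabla\hat f\|$. The remaining estimates follow from \eqref{eqn:v} and the Leibniz rule.
\end{proof}

\subsection{A projective cover}

Filter $\Gcal$ by the subsheaves $\bigoplus_{j\leq k}\Gcal_j$. Consider coherent sheaves $\Pcal$ with filtrations $0=\Pcal_0\subset\dots\subset\Pcal_\ell=\Pcal$ which over $X^\circ$ are filtrations of a vector bundle by subbundles. Write $\Hom_{\leq}$ for the finite dimensional space of filtration preserving holomorphic maps over $X^\circ$.

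\begin{lemma}\label{lem:cover}
There are such a sheaf $\Pcal$ and a map $\kappa\in\Hom_\leq(\Pcal,\Gcal)$, surjective over $X^\circ$ on each step of the filtration, for which
\[
\dim\Hom_\leq(\Pcal,\Ecal)=\dim\Hom_\leq(\Pcal,\Gcal).
\]
\end{lemma}

\begin{proof}
We have $\Hom_\leq(\Pcal,\Gcal)=\bigoplus_j\Hom(\Pcal/\Pcal_{j-1},\Gcal_j)$. The space $\Hom_\leq(\Pcal,\Ecal)$ is filtered by the subspaces $\Hom_\leq(\Pcal,\Ecal_j)$, and its $j$-th quotient injects into $\Hom(\Pcal/\Pcal_{j-1},\Gcal_j)$. So it suffices to arrange that every map $\Pcal/\Pcal_{j-1}\to\Gcal_j$ lifts to a filtered map $\Pcal\to\Ecal_j$.

Start with $\Pcal^{(\ell)}=\Gcal$. Given $\Pcal^{(j)}$, choose a basis $\phi_1,\dots,\phi_p$ of $\Hom(\Pcal^{(j)}/\Pcal^{(j)}_{j-1},\Gcal_j)$. These maps extend over $Z$ because $\Gcal_j$ is reflexive. Let
\[
\Pcal^{(j-1)}=\bigl\{(x,e_1,\dots,e_p)\in\Pcal^{(j)}\oplus\Ecal_j^{\oplus p}:\ \phi_a(x)=e_a\bmod\Ecal_{j-1}\text{ for all }a\bigr\},
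\]
with the induced filtration. Over $X^\circ$ the projection to $\Pcal^{(j)}$ is surjective on each step, with kernel $\Ecal_{j-1}^{\oplus p}$. It therefore induces isomorphisms $\Pcal^{(j-1)}/\Pcal^{(j-1)}_m\simeq\Pcal^{(j)}/\Pcal^{(j)}_m$ for $m\geq j-1$. The projection to $e_a$ is a filtered lift of $\phi_a$.

Neither this step nor the later ones change the quotient by the $(j-1)$-st term of the filtration, and the lifts pull back under the later projections. So we may take $\Pcal=\Pcal^{(0)}$, with $\kappa$ the composite projection.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Choose finitely many systems of local generators $s_{\alpha a}$ of $\Pcal$, on open sets covering $X$, and a subordinate partition of unity $\zeta_\alpha$. For a map $f$ from $\Pcal$ to a hermitian bundle put $|f|^2=\sum\zeta_\alpha|f(s_{\alpha a})|^2$. On overlaps each system is a combination of the others with bounded coefficients. So Lemma \ref{lem:removable} gives $\sup|f|\leq C\|f\|$ for holomorphic maps to $(\Ecal,H_i)$ or to $(\Gcal,\hat H)$.

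Let $v_i$ be the map $v$ for $H_i$, and let $f_{i,a}$ be an $H_i$-orthonormal basis of $\Hom_\leq(\Pcal,\Ecal)$. The maps $v_i^*f_{i,a}:\Pcal\to\Gcal$ are filtered and uniformly bounded, and $\dbar(v_i^*f_{i,a})\to0$ in $L^2$ by Lemma \ref{lem:v}. So along a subsequence they converge in $L^2$ to elements of $\Hom_\leq(\Pcal,\Gcal)$. The limits are orthonormal, because $v_iv_i^*\to1$ in $L^2$. By Lemma \ref{lem:cover} they form a basis. This applies to every subsequence, so the maps $f_i=\sum_a\langle\kappa,v_i^*f_{i,a}\rangle f_{i,a}\in\Hom_\leq(\Pcal,\Ecal)$ satisfy
\begin{equation}\label{eqn:fi}
|f_i|_{H_i}\leq C,\qquad v_i^*f_i\longrightarrow\kappa\quad\text{in }L^2 .
\end{equation}

Now take determinants. Write $\hat\delta_i:\det\Gcal\to\det\Ecal$ for the isomorphism $\hat\delta_\ell$ associated with $H_i$. By \eqref{eqn:v}, $\det v_i$ is a positive function times $\hat\delta_i$. By Lemma \ref{lem:v}, this function and $|\hat\delta_i|$ both tend to $1$ in measure. Hence
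\begin{equation}\label{eqn:det}
\hat\delta_i^{-1}\Lambda^rf_i\longrightarrow\Lambda^r\kappa
\end{equation}
in measure. These maps are holomorphic and lie in the finite dimensional space $\Hom(\Lambda^r\Pcal,\det\Gcal)$. So \eqref{eqn:det} holds in $C^\infty_{loc}(X^\circ)$.

Near a point of $X^\circ$ choose holomorphic sections $s_1,\dots,s_r$ of $\Pcal$ such that $e_a=\kappa(s_a)$ is a frame of $\Gcal$, and put $e_{i,a}=f_i(s_a)$. These sections have bounded $H_i$-norm by \eqref{eqn:fi}. Their wedge product has $H_i$-norm bounded below, by \eqref{eqn:det} and the bound $|\hat\delta_i|\geq C^{-1}$. This proves (1).

Use the frames $e_{i,a}$ and $e_a$ to write everything as matrices. By \eqref{eqn:fi} the matrix of $v_i^*$ tends to the identity in measure. Since $v_iv_i^*\to1$ and $v_i^*K_i-\hat Kv_i^*=v_i^*(K_i-\Psi_i)\to0$, we get $H_i\to\hat H$ and $K_i\to\hat K$ in measure. By Lemma \ref{lem:local}, $H_i\to\hat H$ in $C^1$. The equation expressing $\Delta H_i$ in terms of $H_i$, $dH_i$ and $K_i$ then gives convergence in $W^{2,q}$.

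Choose a smooth filtered right inverse $\tau$ of $\kappa$ over $X^\circ$, and set $\Phi_i=f_i\tau$. By Cramer's rule and \eqref{eqn:det}, the matrix of $f_i$ converges smoothly to that of $\kappa$. So the matrix of $\Phi_i$ converges smoothly to the identity, and (2) follows.

Finally, let $\gr_k$ denote the map induced on the $k$-th graded pieces. On $\Ecal_k$ the map $v_k^*$ is the projection to $\Gcal_k$ followed by $b_k^{-1}|\hat\delta_{k-1}|^{-2}v_k^*v_k$. So \eqref{eqn:fi} gives $b_{i,k}^{-1}\gr_kf_i\to\gr_k\kappa$ in measure. By finite dimensionality the convergence is again locally uniform. Thus $\Phi_i$ is filtered, and $b_{i,k}^{-1}\gr_k\Phi_i$ is uniformly close to the identity on compact sets. Deforming the diagonal blocks linearly to the identity proves (3). \qed

\section{Comparison of singular sets}\label{sec:compare}

In this section $H_i$ is a minimizing sequence. We write $P(A)=\frac1{8\pi^2}\tr(F_A\wedge F_A)$.

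\subsection{A slicing lemma}

Let $Z_j$ be a codimension $2$ component of $Z$. Near a generic point of $Z_j$ choose coordinates $(z',z'')\in\C^2\times\C^{n-2}$ on a product of balls in which $Z=\{z'=0\}$. We may assume that all the $\Ecal_k$ and $\Gcal_k$ are free there. With $\Tcal_k=\Gcal_k/\Qcal_k$, we may also assume that the sheaves $\Ical^a\Tcal_k/\Ical^{a+1}\Tcal_k$ are free on $Z$. Let $\Omega_j=\chi(z')\xi(z'')$, where $\chi$ has compact support and equals $1$ near $0$, and $\xi$ is a compactly supported form of top degree with integral $1$.

\begin{lemma}\label{lem:slice}
$\displaystyle\lim_{i\to\infty}\int\bigl(P(A_i)-P(\hat A)\bigr)\wedge\Omega_j=m_j^{alg}$.
\end{lemma}

\begin{proof}
Let $CS$ be the Chern-Simons form, with $dCS(A,B)=P(A)-P(B)$. For a slice $\Sigma=\{z''=\text{const}\}$ and large $i$, consider
\[
I=\int_\Sigma\chi\bigl(P(A_i)-P(\hat A)\bigr)+\int_\Sigma d\chi\wedge CS(\Phi_i^*A_i,\hat A).
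\]
By Stokes' theorem, $I$ is independent of the two connections. It depends only on the homotopy class of $\Phi_i$ on an annulus containing the support of $d\chi$. It is the value of $ch_2$ on the difference element $[\Gcal]-[\Ecal]\in K(\Sigma,\Sigma-\{0\})$ defined by $\Phi_i$. By Proposition \ref{prop:key}(3) we may replace $\Phi_i$ by a splitting. The difference element is then the sum of the elements defined by the complexes
\[
0\longrightarrow\Ecal_{k-1}|_\Sigma\longrightarrow\Ecal_k|_\Sigma\longrightarrow\Gcal_k|_\Sigma\longrightarrow0 .
\]
Since $\Tcal_k$ is flat over the $z''$-coordinates, this complex is a free resolution of $\Tcal_k|_\Sigma$. The lengths of these modules add up to $m_j^{alg}$. The element defined by a resolution depends only on the module, is additive in exact sequences, and has $ch_2=1$ for the residue field \cite{AH}. So $I=m_j^{alg}$.

Now integrate against $\xi$. The Chern-Simons term tends to $0$ by Proposition \ref{prop:key}(2).
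\end{proof}

\subsection{Proof of Theorem \ref{thm:sequence}}

Convergence modulo gauge follows from Proposition \ref{prop:key}(2), on replacing $\Phi_i$ by the unitary factor in its polar decomposition.

By Proposition \ref{prop:L2}, $P(A_i)$ and $P(\hat A)$ are closed currents of finite mass. Recall that a closed $(2,2)$-current of order zero supported on $Z$ has the form $\sum c_j[Z_j]$ \cite[III.2.11 and III.2.14]{Dem}. The coefficient $c_j$ is its value on $\Omega_j$.

Suppose that $M_i=\int|F_{A_i}|^2dvol_\omega\to\infty$ along a subsequence. The currents $P(A_i)/M_i$ have bounded mass, so a further subsequence converges to a closed current $T$ of order zero. By Proposition \ref{prop:key}, $T$ is supported on $Z$. By Lemma \ref{lem:slice}, $T(\Omega_j)=0$ for all $j$. So $T=0$. But \eqref{eqn:hodge} and the bound on $K_i$ give $T(\omega^{n-2})=(n-2)!/8\pi^2$. This contradiction shows that the energies are bounded.

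Any weak limit of $P(A_i)-P(\hat A)$ is now a closed current of order zero supported on $Z$. By Lemma \ref{lem:slice} it equals $\sum m_j^{alg}[Z_j]$. This is \eqref{eqn:current}. Since $|K_i|^2\to|\hat K|^2$ in $L^1$, \eqref{eqn:measure} follows from \eqref{eqn:hodge}.

Proposition \ref{prop:key} and the inclusion $\sing\Ecal\subset Z$ give $Z^{an}\subset Z$. Conversely, let $x\notin Z^{an}$. Then along a subsequence $F_{A_i}$ is bounded in $L^q$ on a ball $B$ about $x$. The limit in \eqref{eqn:measure} has no singular part on $B$, so $Z\cap B$ has codimension at least $3$. After shrinking $B$, Uhlenbeck's gauge theorem \cite{Uh} gives a weak $W^{1,q}$ limit of the $A_i$ on all of $B$. It defines a holomorphic bundle which is isomorphic to $\Gcal$ on $B-Z$, and hence on $B$ by reflexivity. So we may assume that each $\Gcal_k$ is free on $B$.

We finish with the argument of \cite[Section 2.2]{SW}. By Scheja's theorem \cite{Sch}, $H^1(B-Z,\Ocal)=0$. If $\Ecal_{k-1}$ is free on $B$, then $\Ecal_k\to\Gcal_k$ therefore has a holomorphic right inverse on $B-Z$. This extends to $B$ because $\Ecal_k$ is reflexive. So $\Qcal_k=\Gcal_k$ and $\Ecal_k$ is free on $B$. By induction $\Gr(\Ecal)$ is free on $B$, and $x\notin Z$. \qed

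\section{Convergence of the flow}\label{sec:flow}

Let $H_t$ be an admissible solution of \eqref{eqn:metricflow}, and write $\ee(t)=\ee(H_t)$. Constants may now depend on $H_0$.

\subsection{Decay of the excess}

\begin{proposition}\label{prop:rate}
For $t\geq2$ we have $\displaystyle\int_t^\infty\|\nabla K\|^2=\ee(t)\leq C\,\frac{\log t}{t}$.
\end{proposition}

For bundles over Gauduchon manifolds, convergence of $\ee(t)$ to $0$ follows from \cite{CLZZ}. We obtain the rate from the following lower bound.

\begin{lemma}\label{lem:growth}
For $t\geq2$ we have $\int\log|\delta_k|^2_{H_t}\,dV\geq-t\deg\Ecal_k-C\log t$.
\end{lemma}

\begin{proof}
The induced metrics on $V=\Lambda^{r_k}\Ecal^*$ also solve \eqref{eqn:metricflow}. Over $X^\circ$, $V$ has a filtration whose quotients $V_1,\dots,V_J$ are the bundles $\bigotimes_j\Lambda^{p_j}\Gcal_j^*$ with $\sum p_j=r_k$. These are Hermitian-Einstein, with constants at least $\mu=-\deg\Ecal_k$.

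There is a smooth splitting $\sigma:\bigoplus V_j\to V$ such that $\sigma$, $\sigma^{-1}$ and $a=\sigma^{-1}\dbar\sigma$ are $O(\rho^{-N})$ with respect to $\hat H$ and $H_0$. To construct it, let $g_b$ be local equations for $Z$. For large $M$, multiplication by $g_b^M$ on $V_j$ lifts to a holomorphic map $s_b$ into the $j$-th step of the filtration. Take $\sum\bar g_b^Ms_b/\sum|g_b|^{2M}$ locally, and patch by a partition of unity. The form $a$ is strictly upper triangular.

For $0<\varepsilon<1$ put $w=\varepsilon^{N+2}e^{\varepsilon\Gamma}$. By Lemma \ref{lem:removable}, $w\leq\min(1,C\varepsilon^2\rho^{2N})$. Multiply the metric on $V_j$ by $w^{-j}$. For the new metric on $\bigoplus V_j$, the mean curvature is bounded and at least $\mu-C\varepsilon$, and $|a|\leq C\varepsilon$. Also $|\sigma|\leq C$ with respect to $H_0$. All constants are independent of $\varepsilon$. With respect to $H_t$, the map $\sigma$ is bounded and $|\dbar\sigma|\leq C\varepsilon|\sigma|$. So \eqref{eqn:B2}, applied on $\Hom(\bigoplus V_j,V)$, gives
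\[
\frac d{dt}\|\sigma\|^2=-\langle K\sigma,\sigma\rangle\leq(-\mu+C\varepsilon)\|\sigma\|^2 .
\]
Given $t$, take $\varepsilon=1/t$. Then $\|\sigma\|^2_{H_t}\leq Ce^{-\mu t}$.

Let $h$ be the squared norm of the identity map $(V,H_0)\to(V,H_t)$. Then $h\leq C|\sigma|_{H_t}^2\rho^{-2N}w^{-J}$, and Jensen's inequality gives $\int\log h\,dV\leq-\mu t+C\log t$. By duality $|\delta_k|^2_{H_0}\leq h|\delta_k|^2_{H_t}$. Since $\log|\delta_k|_{H_0}$ is integrable, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
We have $\partial_t\log|\delta_k|^2=-\tr(K\pi_k)$. So \eqref{eqn:CW} and Lemma \ref{lem:growth} give
\begin{equation}\label{eqn:int1}
\int_0^T\langle K-\Psi,\Psi\rangle\,dt\leq C\log T .
\end{equation}
The arithmetic-geometric mean inequality gives $|\iota_k|^2\geq|\delta_{k-1}|^{2-2/q_k}|\delta_k|^{2/q_k}$. By Lemma \ref{lem:growth} and Jensen's inequality, $\log\|f\|^2\geq-\lambda_ft-C\log t$ for each of the maps $f=\delta_k,\iota_k$. On the other hand, \eqref{eqn:freq} gives $\frac d{dt}\log\|f\|^2=-\lambda_f-\|\nabla f\|^2/\|f\|^2$. Hence
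\begin{equation}\label{eqn:int2}
\int_0^T\NN(H_t)\,dt\leq C\log T .
\end{equation}

The mean curvature of $\Hom(\Gcal,\Ecal)$ sends $v$ to $\phi=Kv-v\hat K=(K-\Psi)v$, and $|\nabla\phi|\leq C(|\nabla K|+|\nabla v|)$. So \eqref{eqn:B1} gives $\|\phi\|^2\leq C(\|\nabla v\|^2+\|\nabla K\|^2)$. Writing $K-\Psi=\phi v^*+(K-\Psi)(1-vv^*)$ and using Lemma \ref{lem:v}, we obtain
\[
\|K-\Psi\|^2\leq C\bigl(\NN(H_t)+\|\nabla K\|^2\bigr).
\]
Together with \eqref{eqn:esplit}, \eqref{eqn:energy}, \eqref{eqn:int1} and \eqref{eqn:int2}, this gives $\int_0^T\ee(t)\,dt\leq C\log T$. The proposition follows, since $\ee$ is nonincreasing with derivative $-\|\nabla K\|^2$.
\end{proof}

\subsection{Fixing the gauge}

We now regard $A_t$ as a family of connections on the fixed hermitian bundle $E=(\Ecal|_{X^\circ},H_0)$. Let $\nabla_t$ be the connection on $\Hom(\Gcal,E)$ induced by $\hat A$ and $A_t$, and let $W^{1,2}_t$ be its Sobolev space. Since $\|A_t-A_s\|\leq C\int_s^t\|\nabla K\|$, the bounded elements of $W^{1,2}_t$ do not depend on $t$. The maps $v_t:\Gcal\to E$ satisfy
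\begin{equation}\label{eqn:vt}
|v_t|\leq C,\qquad\|\nabla_tv_t\|+\|v_t^*v_t-1\|\leq C\nu_t,\qquad\nu_t=(\log t/t)^{1/4}.
\end{equation}

Proposition \ref{prop:rate} does not show that $\|\partial_tA\|$ is integrable in time. Instead we construct almost parallel maps $\Gcal\to E$ which move more slowly than $A_t$. Put
\[
\mathfrak a_t(u,\phi)=\langle\nabla_tu,\nabla_t\phi\rangle+\langle(\nabla_t)_{\theta+\bar\theta}\,u,\phi\rangle .
\]
By \eqref{eqn:parts} this is the weak form of $-(\Box'+\Box'')$, and $\operatorname{Re}\mathfrak a_t(u,u)=\|\nabla_tu\|^2$. Along \eqref{eqn:flow},
\[
\Bigl(\frac{\partial}{\partial t}(\Box'+\Box'')\Bigr)u=g^{j\bar k}\bigl((\nabla_{\bar k}K)\nabla_ju-(\nabla_jK)\nabla_{\bar k}u\bigr)+\tfrac12\bigl((\Box''-\Box')K\bigr)u .
\]
The last term vanishes, because $(\Box''-\Box')K=[K,K]$. This cancellation is what makes the argument work. By approximation, it gives for bounded $u,\phi\in W^{1,2}_t$
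\begin{equation}\label{eqn:cancel}
|\mathfrak a_t(u,\phi)-\mathfrak a_s(u,\phi)|\leq C\sup|\phi|\int_s^t\|\nabla K\|\,\|\nabla_\tau u\|\,d\tau .
\end{equation}

Let $\Afr$ be the finite dimensional algebra of parallel endomorphisms of $\Gcal$. For a large integer $T$, let $\Pi$ be the $L^2$-orthogonal projection onto $v_T\Afr$. Given $\eta>0$, call a time $t\geq T$ \emph{good} if some $w\in W^{1,2}_t$ satisfies $\|w-v_T\|+\|\nabla_tw\|\leq\eta$.

\begin{lemma}\label{lem:gap}
There are $\eta$, $T_0$ and $C$ such that the following hold whenever $T\geq T_0$ and $t$ is good.
\begin{enumerate}[(1)]
\item $\|u\|^2\leq C(\|\nabla_tu\|^2+\|\Pi u\|^2)$ for all $u\in W^{1,2}_t$.
\item $v_T=\Pi(v_tc)$ for some $c\in\Afr$ with $|c|\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $t_i\to\infty$, $\|u_i\|\leq C$ and $\|\nabla_{t_i}u_i\|\to0$. We claim that along a subsequence $\|u_i-v_{t_i}c\|\to0$ for some $c\in\Afr$. Indeed, $u_i$ is bounded in $L^{2n/(n-1)}$, and the $\hat A$-derivative of $v_{t_i}^*u_i$ tends to $0$ in $L^1$. So a subsequence of $v_{t_i}^*u_i$ converges in $L^2$ to some $c\in\Afr$. The claim follows from \eqref{eqn:vt}.

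If the lemma is false, there are counterexamples with $\eta_i\to0$, $T_i\to\infty$ and $C_i\to\infty$. Applying the claim to the sections $w_i$ gives $\|v_{T_i}-v_{t_i}c_0\|\to0$, and $c_0$ is unitary by \eqref{eqn:vt}. So $\Pi_i:v_{t_i}\Afr\to v_{T_i}\Afr$ is asymptotically an isometry between spaces of the same dimension. This gives (2) with a fixed constant. If $\|u_i\|=1$ and $\|\nabla_{t_i}u_i\|\to0$, the claim then gives $\|\Pi_iu_i\|\to1$ along a subsequence. So (1) cannot fail either.
\end{proof}

\begin{proposition}\label{prop:w}
If $T$ is sufficiently large, there are uniformly bounded sections $w_j$ of $\Hom(\Gcal,E)$, for integers $j\geq T$, such that
\begin{gather*}
-(\Box'+\Box'')_{A_j}w_j=v_T-\Pi w_j,\qquad\|\nabla_jw_j\|\leq C\nu_j,\\
\|w_T-v_T\|\leq C\nu_T,\qquad\sum_{j\geq J}\|w_{j+1}-w_j\|_{L^1}\leq C(\log J)^{3/4}J^{-1/4}\quad(J\geq T).
\end{gather*}
The constants are independent of $T$.
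\end{proposition}

\begin{proof}
At a good time $t$ the form $\mathfrak b_t(u,\phi)=\mathfrak a_t(u,\phi)+\langle\Pi u,\phi\rangle$ is uniformly bounded and coercive on $W^{1,2}_t$. So for $y\in L^2$ the problem $\mathfrak b_t(u,\cdot)=\langle y,\cdot\rangle$ and its adjoint have unique solutions, with $\|u\|\leq C\|y\|$. In either case Kato's inequality makes $|u|$ a weak subsolution on $X$ of a fixed scalar elliptic equation, with source $|y|+|\Pi u|$. As $\sup|\Pi u|\leq C\|u\|$, the mean value inequality gives
\begin{equation}\label{eqn:sup}
\sup|u|\leq C\sup|y| .
\end{equation}

Define $w_t$ by $\mathfrak b_t(w_t,\cdot)=\langle v_T,\cdot\rangle$. With $c$ as in Lemma \ref{lem:gap}, we have $\mathfrak b_t(w_t-v_tc,\cdot)=-\mathfrak a_t(v_tc,\cdot)$. So $w_t-v_tc$ has $W^{1,2}_t$-norm at most $C\nu_t$, and $\|\nabla_tw_t\|\leq C\nu_t$. The time $t=T$ is good, and there we may take $c=1$.

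Put $L_j=\int_j^{j+1}\|\nabla K\|$. By Proposition \ref{prop:rate},
\[
L_j\leq C\nu_j^2,\qquad\sum_{J\leq j<2J}L_j\leq(J\,\ee(J))^{1/2}\leq C(\log J)^{1/2}.
\]
If $j$ is good, it follows that $\|\nabla_\tau w_j\|\leq C\nu_j$ for $j\leq\tau\leq j+1$.

Suppose that $j$ and $j+1$ are both good. Given $y$ with $|y|\leq1$, let $\phi$ solve $\mathfrak b_{j+1}(\cdot,\phi)=\langle\cdot,y\rangle$. Then
\[
\langle w_{j+1}-w_j,y\rangle=\mathfrak b_{j+1}(w_{j+1}-w_j,\phi)=\mathfrak a_j(w_j,\phi)-\mathfrak a_{j+1}(w_j,\phi).
\]
By \eqref{eqn:cancel} and \eqref{eqn:sup}, $\|w_{j+1}-w_j\|_{L^1}\leq CL_j\nu_j$. Summing over dyadic intervals gives $\sum_{j\geq J}L_j\nu_j\leq C(\log J)^{3/4}J^{-1/4}$.

It remains to show that all integers $j\geq T$ are good. If $T,\dots,j$ are good, the estimates above bound $\|w_j-v_T\|+\|\nabla_{j+1}w_j\|$ by a quantity which depends only on $T$ and tends to $0$ as $T\to\infty$. For large $T$ it is less than $\eta$, so $j+1$ is good.
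\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:rate}, $H_{t_i}$ is minimizing whenever $t_i\to\infty$. So Theorem \ref{thm:sequence} gives (1) and (3), with $\hat A$ in place of $A_\infty$. On finite time intervals the energy is bounded by the remark after Proposition \ref{prop:L2}. It remains to prove (2). All the estimates below are on compact subsets of $X^\circ$.

By Proposition \ref{prop:key}(1) and the bound on $K$, there are local holomorphic frames in which $H_s$ is uniformly bounded above and below for $|s-t|\leq1$. By Lemma \ref{lem:local}, $A_t$ is uniformly bounded in every $C^k$ in suitable local gauges. Interpolation then gives
\begin{equation}\label{eqn:interp}
|\nabla_{A_t}^k\partial_tA|\leq C_{k,\varepsilon}\|\nabla K\|^{1-\varepsilon}
\end{equation}
for all $k$ and $0<\varepsilon<1$. By Proposition \ref{prop:rate} and H\"older's inequality on dyadic intervals, $\int_0^t\|\nabla K\|^{1-\varepsilon}=O(t^{2\varepsilon})$. Integrating \eqref{eqn:interp} and inducting on $k$, we find
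\[
\|A_t-A_0\|_{C^k}=O(t^\varepsilon)\qquad\text{for all }k\text{ and all }\varepsilon>0 .
\]

The sections $w_j$ are uniformly bounded, and the right hand side of their equation is bounded in a fixed finite dimensional space of smooth sections. Elliptic estimates on balls of radius $j^{-\varepsilon}$ therefore give $\|w_j\|_{C^k}=O(j^\varepsilon)$ for all $k$ and $\varepsilon>0$. Interpolate between these bounds and those of Proposition \ref{prop:w}, first for the differences $w_j-w_{j'}$ with $j\leq j'\leq2j$, and then sum dyadically. We obtain a smooth limit $w_\infty$ with
\[
\|w_j-w_\infty\|_{C^k}+\|\nabla_jw_j\|_{C^k}=O(j^{-\alpha})\qquad\text{for all }k\text{ and all }\alpha<1/4 .
\]

The endomorphism $w_\infty^*w_\infty$ is $\hat A$-parallel. It is close to the identity in $L^2$ if $T$ was chosen large, so $w_\infty$ is invertible everywhere on $X^\circ$. Hence
\[
A_j-A_0=(\nabla_jw_j-\nabla_0w_j)\,w_j^{-1}
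\]
converges in $C^k$ at the rate $j^{-\alpha}$. The limit $A_\infty$ makes $w_\infty$ parallel, so $w_\infty(w_\infty^*w_\infty)^{-1/2}$ is a unitary equivalence between $\hat A$ and $A_\infty$. Finally, for $j\leq t\leq j+1$, \eqref{eqn:interp} and the bound $L_j\leq C\nu_j^2$ give $\|A_t-A_j\|_{C^k}=O(j^{-\alpha})$. This proves (2) and completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
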